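# Proportional response converges in polylogarithmic time, and the round complexity of Fisher markets and density decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chan and Xue showed that density decomposition, universally closest refinements and symmetric Fisher market equilibrium are the same problem. Their approximation results need a small multiplicative error at every vertex. They obtain it from proportional response, whose known bounds for this error are polynomial in the number $n$ of agents.

We prove that unmodified proportional response brings every price and utility of any linear Fisher market within a factor $1\pm\varepsilon$ of equilibrium in $O(\varepsilon^{-2}\log^3 n)$ rounds, for polynomially bounded data. We then give a local price dynamics that needs only $\tilde O(1/\varepsilon)$ rounds. Both exponents of $\varepsilon$ are optimal, and for buyers of bounded degree the price bounds are optimal up to constant factors. In particular, approximating all local densities of a graph takes $\Theta(\varepsilon^{-1}\log n)$ rounds in both LOCAL and deterministic CONGEST. This settles a question of Christiansen, van der Hoog and Rotenberg.

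## 1. Introduction

### 1.1 Setting

A linear Fisher market has buyers $i$ with budgets $B_i>0$, goods $j$ in unit supply, and values $v_{ij}\ge0$. The pairs with $v_{ij}>0$ form a bipartite graph $E$ on $n$ agents, none isolated.

*Bids* are numbers $b_{ij}\ge0$ on $E$ with $\sum_j b_{ij}=B_i$. They determine prices $p_j=\sum_i b_{ij}$ and utilities $u_i=\sum_j v_{ij}b_{ij}/p_j$. Bids $b^*$ are an *equilibrium* if all prices are positive and each buyer bids only on goods maximizing $v_{ij}/p_j^*$. An equilibrium exists, and $p^*,u^*$ are unique [EG]. We measure error at the worst agent:
$$\operatorname{err}(b)=\max\Big\{\max_j\big|\log (p_j/p_j^*)\big|,\ \max_i\big|\log (u_i/u_i^*)\big|\Big\}.$$

*Proportional response* (PR) [WZ, Z] starts from $b^0_{ij}=B_i\pi_{ij}$, where $\pi_i$ is a positive probability vector on the neighbours of $i$. It iterates
$$b^{t+1}_{ij}=B_i\,\frac{v_{ij}b^t_{ij}/p^t_j}{u_i^t}.$$

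We normalize $\sum_iB_i=1$. Our algorithms commute with scaling the budgets, so no agent needs to know this sum. Fix $\Lambda\ge1$ and $L\ge\max\{1,\log\Lambda\}$ such that
$$\pi_{ij}\ge e^{-\Lambda}\ \text{ on }E,\qquad \max_i \frac{B_iv_{ij}}{\sum_k v_{ik}}\ge e^{-L}\ \text{ for every good }j. \tag{1}$$
For uniform $\pi_i$ we can take $\Lambda=\max\{1,\log d\}$, where $d$ is the largest degree of a buyer. If the data are also integers at most $K$, we can take $L=O(\log(nK))$.

A market is *symmetric* if $v_{ij}=a_j$ on $E$. View the buyers as hyperedges and the goods as vertices of weight $a_j$. Then $p_j^*/a_j$ is the density of $j$ in the density decomposition [CX, DCS], also called its *local density*.

### 1.2 Previous results

**Proportional response.** Zhang [Z] gave the first polynomial bound. Birnbaum, Devanur and Xiao [BDX] identified PR with mirror descent and proved an $O(\log n/T)$ rate for a global objective. For multiplicative error in every price, their bound is $O\big(n\log n/(v_{\min}\varepsilon^2)\big)$ rounds, where $v_{\min}$ is the smallest positive value of $v_{ij}/\sum_kv_{ik}$. Chan and Xue [CX, §7] use this bound and extend it to both sides of a symmetric market. Other work treats wider classes of utilities [CCT]. I know of no earlier polylogarithmic bound on $\operatorname{err}$.

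**Local density.** For unweighted graphs, Christiansen, van der Hoog and Rotenberg [CHR] obtain $O(\varepsilon^{-2}\log^2n)$ rounds in LOCAL, and ask whether this is tight. In CONGEST they obtain $\mathrm{poly}(\log n,1/\varepsilon)$ rounds with randomness, and $\mathrm{poly}(\log n,1/\varepsilon)\,2^{O(\sqrt{\log n})}$ rounds deterministically. The first-order methods of [DCS, HQC] have absolute error guarantees with polynomial factors.

**Global objectives.** There are $\tilde O(1/\varepsilon)$-iteration methods for the maximum density [NE] and, very recently, for packing and covering LPs [DK]. There are $\mathrm{poly}(\log n,1/\varepsilon)$-round CONGEST algorithms for load-balancing objectives [ALPZ, BGW]. These results approximate objective values, whereas we approximate every coordinate of the optimizer.

Chen, Jiang and So [CJS] give an accelerated price adjustment for linear markets; I know of no polylogarithmic dependence on $n$ for it. Centrally, the equilibrium can be computed in almost-linear time by convex flow [CKL+].

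### 1.3 New results

**Theorem 1.** In every linear Fisher market, for every $T\ge16L\Lambda^2$, PR satisfies
$$\operatorname{err}(b^T)\le 30\,\Lambda\sqrt{L/T}.$$

Thus $O(L\Lambda^2/\varepsilon^2)$ rounds suffice. The bound is for the last iterate, and it improves the dependence on $n$ and $1/v_{\min}$ exponentially.

In a *round*, each good sends one number to its neighbours, and each buyer sends one number back along each edge. Our rounds take $O(|E|)$ arithmetic operations and $O(\log n)$ parallel depth.

**Theorem 2.** Let $0<\varepsilon\le1/2$, and enlarge $L$ if necessary so that $L\ge\log(1/\varepsilon)$. There is a deterministic algorithm, whose agents know only their own data and $L,\Lambda,\varepsilon$, with the following guarantees.

* (a) After $O(L\Lambda/\varepsilon)$ rounds, each good knows $p^*_j$ and each buyer knows $u_i^*$ within a factor $e^{\pm\varepsilon}$.
* (b) After $O(L^2\Lambda/\varepsilon)$ rounds, the buyers hold bids $b$ with $\operatorname{err}(b)\le\varepsilon$.

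For uniform $\pi$ and integer data at most $K$, messages of $O(\log(nK/\varepsilon))$ bits suffice.

**Theorem 3.** Let $0<\varepsilon\le1/12$ and $L\ge48\log(1/\varepsilon)$. Consider symmetric markets satisfying (1), with buyers of degree two, uniform $\pi$ and $\Lambda=1$.

* (a) Any algorithm that computes all prices within $e^{\pm\varepsilon}$ on these markets must communicate over distance at least $L/(18\varepsilon)$ in $E$, even with unbounded messages.
* (b) On one such market, PR has $\operatorname{err}(b^t)>\varepsilon$ whenever $t+1\le L/(432\varepsilon^2)$.

So Theorems 1 and 2(a) are tight for buyers of bounded degree. In general, gaps of $\Lambda^2$ in Theorem 1, $\Lambda$ in Theorem 2(a) and $L\Lambda$ in Theorem 2(b) remain.

**Corollary 4.** Let $n^{-0.99}\le\varepsilon\le1/6$. Computing the local density of every vertex of an $n$-vertex graph within $e^{\pm\varepsilon}$ takes $\Theta(\varepsilon^{-1}\log n)$ rounds. The upper bound is deterministic and uses $O(\log n)$-bit broadcasts. The lower bound holds in LOCAL.

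Section 6 gives further consequences, for universally closest refinements and for Sinkhorn scaling.

**Methods.** Theorem 1 uses a new potential that compares each price with its own past. Its growth in one step is bounded by a difference of two Rényi divergences, whose first-order terms cancel.

Theorem 2 uses Nesterov's smoothing and acceleration [N1, N2] with a limit on the speed of each price. A heavily overdemanded good moves at the speed limit, so it contributes no discretization error. We obtain worst-coordinate bounds by weighting the energy exponentially, an idea familiar from the Agmon and Davies estimates in PDE. Here the weights depend on the current iterate.

## 2. Smoothed demand

For $\sigma\ge1$ and a vector $x$ of log-prices, define
$$\nu_{ij}(x)=\frac{\pi_{ij}(v_{ij}e^{-x_j})^\sigma}{\sum_k\pi_{ik}(v_{ik}e^{-x_k})^\sigma},\qquad b_{ij}(x)=B_i\nu_{ij}(x),\qquad s_j(x)=\sum_ib_{ij}(x).$$
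This is the spending of buyers with CES utilities. If $\|x-x'\|_\infty\le a/\sigma$, then
$$e^{-2a}\le b_{ij}(x)/b_{ij}(x')\le e^{2a}. \tag{2}$$

Put $y^*=\log p^*$ and $\chi_i=\max_jv_{ij}/p_j^*$. Then $B_i\chi_i=u_i^*\le\sum_kv_{ik}$, so (1) gives $p_j^*\ge e^{-L}$. Also $\sum_jp^*_j=1$. For the analysis only, define
$$F_j=\sigma(x_j-y_j^*),\qquad G_i=-\log\sum_j\pi_{ij}\Big(\frac{v_{ij}}{\chi_ip_j^*}\Big)^{\sigma}e^{-F_j}.$$
The function $G_i$ is concave in $F$, with gradient $\nu_i$.

We have $\nu_{ij}=\pi_{ij}\big(v_{ij}/(\chi_ip_j^*)\big)^\sigma e^{G_i-F_j}$. The ratio in parentheses is at most $1$, and equals $1$ when $b^*_{ij}>0$. Hence
$$\sum_j\nu_{ij}e^{F_j-G_i}\le1,\qquad\text{and}\qquad G_i\le F_j+\Lambda\ \text{ whenever }b^*_{ij}>0. \tag{3}$$
For real $\lambda$, let $\Psi=\sum_jp_j^*e^{\lambda F_j}$ and $\Upsilon=\sum_iB_ie^{\lambda G_i}$. Exponentiating the second part of (3) and summing against $b^*$ gives
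$$\Upsilon\le e^{\lambda\Lambda}\Psi\quad(\lambda>0),\qquad \Upsilon\ge e^{\lambda\Lambda}\Psi\quad(\lambda<0). \tag{4}$$

The next lemma says that prices which nearly clear the smoothed market are close to the true equilibrium. It is an analogue of the theorem on approximately fair orientations in [CHR].

**Lemma 5.** Let $r(\sigma)=2\sqrt{L\Lambda/\sigma}+(L+\Lambda)/\sigma$. If $\|\log s(x)-x\|_\infty\le\delta$, then
$$\|x-y^*\|_\infty\le\delta+r(\sigma),\qquad \operatorname{err}(b(x))\le2\delta+2r(\sigma).$$

*Proof.* Let $\zeta_j=e^{x_j}/p_j^*$ and $1\le k\le\sigma$. By (3) and Jensen's inequality,
$$\sum_j\nu_{ij}\zeta_j^k\le e^{kG_i/\sigma},\qquad \sum_j\nu_{ij}\zeta_j^{-k}\ge e^{-kG_i/\sigma}.$$
Multiply by $B_i$, sum over $i$, and apply (4) with $\lambda=\pm k/\sigma$. Since $s_j$ is within $e^{\pm\delta}$ of $p_j^*\zeta_j$, we obtain
$$\sum_jp_j^*\zeta_j^{k+1}\le e^{\delta+k\Lambda/\sigma}\sum_jp_j^*\zeta_j^k,\qquad \sum_jp_j^*\zeta_j^{-k}\le e^{\delta+k\Lambda/\sigma}\sum_jp_j^*\zeta_j^{-(k-1)}.$$
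Take norms with respect to the probability vector $p^*$. By monotonicity of power means, $\|\zeta\|_{k+1}$ and $\|1/\zeta\|_k$ are at most $e^{\delta+k\Lambda/\sigma}$. As $p_j^*\ge e^{-L}$,
$$|\log\zeta_j|\le\delta+k\Lambda/\sigma+L/k.$$
Taking $k$ to be the point of $[1,\sigma]$ nearest to $\sqrt{L\sigma/\Lambda}$ proves the first claim.

Write $r=r(\sigma)$. The prices $s_j$ of the bids $b(x)$ are within $e^{\pm(2\delta+r)}$ of $p^*_j$. Therefore $u_i=\sum_jb_{ij}v_{ij}/s_j\le e^{2\delta+r}u_i^*$. Conversely, with $z_j=v_{ij}e^{-x_j}$,
$$\frac{e^{\delta}u_i}{B_i}\ge\frac{\sum_j\pi_{ij}z_j^{\sigma+1}}{\sum_j\pi_{ij}z_j^\sigma}\ge\Big(\sum_j\pi_{ij}z_j^\sigma\Big)^{1/\sigma}\ge e^{-\Lambda/\sigma}\max_jz_j\ge e^{-\delta-2r}\chi_i.\qquad∎$$

## 3. Proportional response

For $t\ge1$ let $q^t_j=\big(\prod_{\tau<t}p_j^\tau\big)^{1/t}$. Unrolling the PR rule shows that
$$b^t=b(\log q^t)\quad\text{with }\sigma=t. \tag{5}$$
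By Lemma 5 it suffices to show that $p^T$ is close to $q^T$. We use the potential
$$\Phi_t=\sum_jp_j^t\prod_{\tau<t}\Big(\frac{p_j^t}{p_j^\tau}\Big)^{\lambda},\qquad\Phi_0=1.$$

**Lemma 6.** Let $\nu,\pi$ be positive probability vectors with all $\pi_j\ge e^{-\Lambda}$. Put $X_j=\log(\nu_j/\pi_j)$, $\mu=\mathbb E_\nu X$ and $\psi(a)=\log\mathbb E_\nu e^{aX}$. For $-1\le a\le1/\Lambda$,
$$a\mu\le\psi(a)\le a\mu+2\Lambda^2a^2.$$

*Proof.* The lower bound is Jensen's inequality. For the upper bound let $f(z)=e^z-1-z$, so that $\psi(a)\le a\mu+\mathbb E_\nu f(aX)$. Recall that $f(z)\le z^2$ for $z\le1$.

If $X\ge0$, then $X\le\Lambda$, so $f(aX)\le a^2\Lambda^2$. If $X<0$, the power series and $|a|\le1$ give $f(aX)\le a^2f(|X|)\le a^2e^{-X}$. Since $\mathbb E_\nu e^{-X}=1$, we get $\mathbb E_\nu f(aX)\le a^2(\Lambda^2+1)$. ∎

**Lemma 7.** If $t\ge1$, $|\lambda|\le1/\Lambda$ and $k:=1+\lambda t\notin(0,1)$, then
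$$\log(\Phi_t/\Phi_{t-1})\le2\Lambda^2\big(\lambda^2+\max\{\lambda,0\}/t\big).$$

*Proof.* Write $q=q^t$. The product defining $\Phi_{t-1}$ may be extended to $\tau=t-1$, since that factor is $1$. So both potentials can be written with the same vector $q$ and the same exponent:
$$\Phi_{t-1}=\sum_jq_j(p_j^{t-1}/q_j)^k,\qquad\Phi_t=\sum_jq_j(p_j^t/q_j)^k.$$
Let $M_{ij}=b_{ij}^{t-1}q_j/p_j^{t-1}$. Its column sums are $q_j$; call its row sums $M_i$. The function $z^k$ is convex on $(0,\infty)$. Jensen's inequality, applied in each column and then in each row, gives
$$\Phi_t\le\sum_{ij}M_{ij}\Big(\frac{b^t_{ij}}{M_{ij}}\Big)^k,\qquad \Phi_{t-1}=\sum_{ij}M_{ij}\Big(\frac{b^{t-1}_{ij}}{M_{ij}}\Big)^k\ge\sum_iM_i\Big(\frac{B_i}{M_i}\Big)^k. \tag{6}$$

Fix $i$, and use the notation of Lemma 6 with $\nu_j=b^t_{ij}/B_i$ and $\pi=\pi_i$. The PR rule says $\nu_j\propto M_{ij}v_{ij}/q_j$, and (5) says $v_{ij}/q_j\propto e^{X_j/t}$. Hence $M_{ij}/M_i=\nu_je^{-X_j/t-\psi(-1/t)}$, and
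$$\sum_jM_{ij}\Big(\frac{b^t_{ij}}{M_{ij}}\Big)^k=M_i\Big(\frac{B_i}{M_i}\Big)^k\sum_j\nu_j\Big(\frac{\nu_jM_i}{M_{ij}}\Big)^{\lambda t}=M_i\Big(\frac{B_i}{M_i}\Big)^ke^{\psi(\lambda)+\lambda t\,\psi(-1/t)}.$$
Apply the upper bound of Lemma 6 to $\psi(\lambda)$. To $\psi(-1/t)$ apply the upper bound if $\lambda>0$ and the lower bound if $\lambda<0$. The terms containing $\mu$ cancel, and (6) gives the claim. ∎

**Proof of Theorem 1.** Put $\eta=\Lambda\sqrt{L/T}\le1/4$ and $N=\lceil\Lambda^2/\eta\rceil$. Then $\Lambda\le N\le T/2$, and
$$LN/T\le2\eta,\qquad\Lambda^2/N\le\eta,\qquad\Lambda^2(1+\log T)/T\le3\eta.$$
The last bound holds because $1+\log T\le3L+2\log(1/\eta)\le3L/\eta$.

For $\lambda=1/N$, Lemma 7 applies at every step and gives
$$\log\Phi_T\le2\Lambda^2\big(T/N^2+(1+\log T)/N\big).$$
For $\lambda=-1/N$, the AM–GM inequality gives $\Phi_N=\sum_jq_j^N\le1$. Lemma 7 applies for $t>N$, so $\log\Phi_T\le2\Lambda^2T/N^2$.

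Next we bound $q^T$ from below. Since $u_i^\tau\le\sum_kv_{ik}$,
$$1\ge\frac{b^T_{ij}}{B_i}=\pi_{ij}\prod_{\tau<T}\frac{B_iv_{ij}}{u_i^\tau p_j^\tau}\ge e^{-\Lambda}\Big(\frac{B_iv_{ij}}{q_j^T\sum_kv_{ik}}\Big)^T.$$
By (1), $q_j^T\ge e^{-L-\Lambda/T}\ge e^{-2L}$.

Let $d_j=p_j^T/q_j^T$, so that $e^{-2L}d_j^{1+\lambda T}\le\Phi_T$. If $d_j\ge1$, take $\lambda=1/N$ to get
$$\log d_j\le 2LN/T+2\Lambda^2/N+2\Lambda^2(1+\log T)/T\le12\eta.$$
If $d_j<1$, take $\lambda=-1/N$ and use $T/N-1\ge T/(2N)$ to get
$$-\log d_j\le4LN/T+4\Lambda^2/N\le12\eta.$$
Finally $r(T)\le3\eta$. Lemma 5 with $\delta=12\eta$ gives $\operatorname{err}(b^T)\le30\eta$. ∎

## 4. The accelerated dynamics

In one round the goods post $x$ and learn $s(x)$. To allow rounding, we assume only that good $j$ learns a number $\tilde s_j$ with $|\tilde s_j-s_j|\le\xi s_j$. Here $\xi=e^{-C_0L}$, for a sufficiently large absolute constant $C_0$.

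For this it suffices to send $x_j$ to within $\xi/(8\sigma)$ and $\log b_{ij}$ to within $\xi/4$. With uniform $\pi$ and integer data, these numbers have magnitude $\mathrm{poly}(n,K,1/\varepsilon)$ throughout the algorithm. This gives the message size in Theorem 2.

### 4.1 A constant-factor start

**Lemma 8.** For each $\sigma\ge1$ there is a unique $y^\sigma$ with $\log s(y^\sigma)=y^\sigma$, and $\|y^\sigma-y^*\|_\infty\le r(\sigma)$. In $O(L\Lambda)$ rounds the goods can find $\bar x$ with $\|\bar x-y^*\|_\infty\le1$.

*Proof.* We use ordinary tâtonnement (compare [CF]). Each coordinate of $\sigma x+\log s(x)$ is nondecreasing in $x$, and increases by $\sigma a$ when $a$ is added to all coordinates of $x$. So the map
$$x\mapsto\frac{\sigma x+\log s(x)}{\sigma+1}$$
contracts $\|\cdot\|_\infty$ by the factor $\sigma/(\sigma+1)$. Its fixed point is $y^\sigma$, and Lemma 5 applies to it with $\delta=0$.

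Start from $x_j=\log\sum_iB_i\pi_{ij}\in[-L-\Lambda,0]$. For $\sigma=1,2,4,\dots$, apply the map $2(\sigma+1)$ times. Stop after the first stage with $r(\sigma)\le1/2$. This takes $O(L\Lambda)$ rounds. Since $r(\sigma)\le2r(2\sigma)$, every stage has $r(\sigma)\ge1/4$.

Inductively, a stage starts within $4r(\sigma)$ of $y^*$, and hence within $5r(\sigma)$ of $y^\sigma$. It ends within $5e^{-2}r(\sigma)+2\xi\le r(\sigma)$ of $y^\sigma$, and hence within $2r(\sigma)\le4r(2\sigma)$ of $y^*$. ∎

Set $h=1/20$, and give good $j$ the *mass* $m_j=e^{\bar x_j+2}/h$. Then
$$e\,p_j^*\le hm_j\le e^3p_j^*. \tag{7}$$

### 4.2 Momentum with a speed limit

A *phase* has a parameter $\theta\in[e^{-L},1]$ and uses $\sigma=L\Lambda/\theta^2$. It starts from log-prices $x^0$ and velocities $w_j^0=h$. In round $t$, good $j$ posts $\hat x_j=x_j^t+w_j^t/\sigma$ and learns an approximation $\tilde s_j$ to $\hat s_j=s_j(\hat x)$. With $P_j=\min\{e^{\hat x_j},hm_j\}$, it then sets
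$$w_j^{t+1}=\operatorname{clip}_{[-h,h]}\left(\frac{w_j^t+(\tilde s_j-P_j)/m_j}{1+\theta}\right),\qquad x_j^{t+1}=x_j^t+\frac{w_j^{t+1}}{\sigma}.$$

In what follows, unmarked symbols refer to time $t$, primes to time $t+1$, and hats to the point $\hat x$. Put $\Delta=w'-w$. Then $\hat F=F+w$ and $F'=F+w'=\hat F+\Delta$.

**Lemma 9.** For every good $j$, buyer $i$, number $z\in[-h,h]$ and vector $Z$:
$$\hat s_j\Delta_j^2\le0.3\,m_j\Delta_j^2, \tag{8}$$
$$\tfrac{m_j}2\big[(w_j'-z)^2-(w_j-z)^2+\Delta_j^2\big]\le(\tilde s_j-P_j-\theta m_jw_j')(w_j'-z), \tag{9}$$
$$G_i(F')-G_i(Z)\ge\sum_j\hat\nu_{ij}\,(F_j'-Z_j-\Delta_j^2). \tag{10}$$

*Proof.* If a round produces $w_j'<h$, then $\tilde s_j<P_j+3hm_j\le m_j/5$ in that round. Suppose $\Delta_j\ne0$. Then $w'_j<h$ or $w_j<h$, and the second case forces $t\ge1$. So $\tilde s_j<m_j/5$ in this round or in the previous one. Consecutive posted vectors differ by at most $3h/\sigma$. By (2), $\hat s_j\le e^{6h}m_j/(5(1-\xi))\le0.3m_j$. This proves (8).

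The left side of (9) equals $m_j\Delta_j(w_j'-z)$. So (9) is the optimality condition for projection onto $[-h,h]$.

For (10), concavity gives $G_i(\hat F)-G_i(Z)\ge\sum_j\hat\nu_{ij}(\hat F_j-Z_j)$. Add to this
$$G_i(F')-G_i(\hat F)=-\log\sum_j\hat\nu_{ij}e^{-\Delta_j}\ge\sum_j\hat\nu_{ij}(\Delta_j-\Delta_j^2).\qquad∎$$

### 4.3 The weighted energy estimate

**Lemma 10.** There are absolute constants $c>0$ and $C\ge1$ such that, if $\|x^0-y^*\|_\infty\le D$, then for all $t\ge0$,
$$\|x^t-y^*\|_\infty\le\max\{D-ct/\sigma,\,0\}+C\theta.$$

*Proof.* Fix a sign $\kappa\in\{+1,-1\}$. Put $\lambda=\kappa\gamma\theta/\Lambda$ and $z=-\kappa h$, where $\gamma\le1/4$ is a small absolute constant chosen in Step 4. Until then, constants in $O(\cdot)$ do not depend on $\gamma$. We take $C_0$ large enough that $\xi\le\gamma\theta$.

Define weights $\omega_j=e^{\lambda F_j}$ and $\Gamma_i=e^{\lambda G_i}$, so that $\Psi=\sum_jp_j^*\omega_j$ and $\Upsilon=\sum_iB_i\Gamma_i$. Let
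$$U=\kappa(\Psi-\Upsilon),\qquad Q=\theta\Psi+|U|.$$
By (4), $U\ge-2\gamma\theta\Psi$. Also $\Psi+\Upsilon\le2\Psi+|U|$. Hence
$$U\ge|U|-4\gamma\theta\Psi,\qquad(|\lambda|+\xi)(\Psi+\Upsilon)\le4\gamma Q. \tag{11}$$

If $\kappa=+1$, let $A=\sum_{ij}b_{ij}(x)\,(\Gamma_i-\omega_j)_+\,(w_j+h)$. If $\kappa=-1$, let $A=0$. In both cases $0\le A\le\Upsilon$. The energy is
$$W=\sum_jm_j\omega_j\Big(\frac{\theta h}{|\lambda|}+\frac{(w_j-z)^2}2\Big)+\frac{\Psi-\Upsilon}{\lambda}+\frac A2.$$
By (7) and (11),
$$Q\le|\lambda|W\le O(Q). \tag{12}$$

*Step 1: the change in one round.* Each $F_j$ and $G_i$ changes by at most $h$. Thus
$$\omega_j'=\omega_j\big(1+\lambda w_j'+O(\lambda^2)\big),\qquad\Gamma_i'=\Gamma_i\big(1+\lambda(G_i'-G_i)+O(\lambda^2)\big).$$
Up to errors $O(|\lambda|(\Psi+\Upsilon))=O(\gamma Q)$, the parts of $W$ change as follows.

* The term $\frac{\theta h}{|\lambda|}\sum_j m_j\omega_j$ changes by $-\theta z\sum_jm_j\omega_jw_j'$.
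* By (8) and (9), the quadratic term changes by at most $\sum_j\omega_j\big[(\tilde s_j-P_j-\theta m_jw_j')(w_j'-z)-\hat s_j\Delta_j^2\big]$.
* The term $\Psi/\lambda$ changes by $\sum_jp_j^*\omega_jw_j'$.
* By (10) with $Z=F$, the term $-\Upsilon/\lambda$ changes by at most $-\sum_{ij}\hat b_{ij}\Gamma_i(w_j'-\Delta_j^2)$.

Write $w'_j=(w'_j-z)+z$ in the last two items, and note that $z(\Psi-\Upsilon)=-hU$. Adding gives
$$W'-W\le I+\tfrac12(A'-A)-J-hU+O(\gamma Q), \tag{13}$$
where
$$I=\sum_{ij}\hat b_{ij}(\omega_j-\Gamma_i)(w_j'-z-\Delta_j^2)+\sum_j\omega_j(\tilde s_j-\hat s_j)(w_j'-z),$$
$$J=\sum_j\omega_j\big[(P_j-p_j^*)(w_j'-z)+\theta m_j(w_j')^2\big].$$

*Step 2: $I+\frac12(A'-A)\le O(\gamma Q)$.* For real $a$ we have $(\kappa(e^{\lambda a}-1))_+\le|\lambda|e^a$, because $|\lambda|\le1$. Take $a=F_j-G_i$, and use (3) together with $\hat b_{ij}\le e^{2h}b_{ij}(x)$. This gives
$$\sum_{ij}\hat b_{ij}\big(\kappa(\omega_j-\Gamma_i)\big)_+\le2|\lambda|\Upsilon. \tag{14}$$

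Suppose $\kappa=-1$, so $z=h$. The numbers $h-w_j'+\Delta_j^2$ lie in $[0,1]$. By (14),
$$I\le\sum_{ij}\hat b_{ij}(h-w_j'+\Delta_j^2)\big(\Gamma_i-(1-\xi)\omega_j\big)\le(2|\lambda|+\xi)\Upsilon=O(\gamma Q).$$

Suppose $\kappa=+1$, so $z=-h$. By (14), $\sum_j\omega_j\hat s_j\le3\Upsilon$, so the second sum in $I$ is $O(\gamma Q)$. Also by (14), the pairs with $\omega_j>\Gamma_i$ contribute $O(\gamma Q)$ to the first sum. For the other pairs we use
$$\Delta_j^2\le2h|\Delta_j|\le0.1\big[(w_j'+h)+(w_j+h)\big].$$
It follows that
$$I\le\sum_{ij}\hat b_{ij}(\Gamma_i-\omega_j)_+\big[0.1(w_j+h)-0.9(w_j'+h)\big]+O(\gamma Q).$$
By (2), $0.1\,\hat b_{ij}\le\frac12b_{ij}(x)$ and $0.9\,\hat b_{ij}\ge\frac12b_{ij}(x')$. Moreover $(\Gamma_i'-\omega_j')_+\le(\Gamma_i-\omega_j)_++O(\lambda)\Gamma_i$. Hence $I\le\frac12(A-A')+O(\gamma Q)$.

*Step 3: $J\ge\theta\Psi/50-O(e^L)$.* Consider a good with $\kappa(\hat x_j-y_j^*)\ge\theta$. By (7), $\kappa(P_j-p_j^*)\ge\theta p_j^*/2$ and $m_j\ge50p_j^*$. Its bracket in $J$ is therefore at least
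$$\theta p_j^*\Big[\frac{\kappa w_j'+h}2+50(w_j')^2\Big]\ge\theta p_j^*\Big[\frac1{40}-\frac1{800}\Big]\ge\frac{\theta p_j^*}{50}.$$
Every other good has $\omega_j\le e^{|\lambda|(\sigma\theta+h)}\le e^L$, since $|\lambda|\sigma\theta=\gamma L$. Its bracket is $O(p_j^*)$ in absolute value. So these goods contribute $O(e^L)$ to both $J$ and $\Psi$.

*Step 4: conclusion.* Insert Steps 2 and 3 into (13), and use (11):
$$W'-W\le-Q/50+O(\gamma Q)+O(e^L).$$
Fix $\gamma$ so that the middle term is at most $Q/100$. By (12), $W'\le(1-c|\lambda|)W+O(e^L)$ for an absolute constant $c\in(0,1)$.

At time $0$ we have $|F_j|\le\sigma D$, and (3) gives $|G_i|\le\sigma D+\Lambda$. So $Q=O(e^{|\lambda|\sigma D})$ at time $0$. At time $t$, therefore,
$$\theta p_j^*e^{\lambda F_j}\le Q\le|\lambda|W\le O\big(e^{|\lambda|(\sigma D-ct)}+e^L\big).$$
Since $\theta p_j^*\ge e^{-2L}$, this gives $\lambda F_j\le|\lambda|\max\{\sigma D-ct,0\}+O(L)$. Divide by $|\lambda|\sigma=\gamma L/\theta$, and use both signs $\kappa$. ∎

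**Proof of Theorem 2(a).** Start from $\bar x$ and run phases with $\theta=1,\frac12,\frac14,\dots$. Stop after the first phase with $\theta\le\varepsilon/(20C)$. Increasing $L$ by a constant at the outset ensures $\theta\ge e^{-L}$.

Each phase starts within $2C\theta$ of $y^*$. By Lemma 10 it is within $C\theta$ after $\lceil2C\theta\sigma/c\rceil=O(L\Lambda/\theta)$ rounds. These lengths sum to $O(L\Lambda/\varepsilon)$. Good $j$ outputs $e^{x_j}$, and buyer $i$ outputs $B_i\max_jv_{ij}e^{-x_j}$. ∎

### 4.4 From prices to bids

**Proof of Theorem 2(b).** We let the last phase run longer and show that it converges linearly to $y^\sigma$.

Throughout this phase, $\|x^t-y^*\|_\infty\le3C\theta$ by Lemma 10. Also $\|y^\sigma-y^*\|_\infty\le r(\sigma)\le4\theta$. So $x^t$, $\hat x$ and $y^\sigma$ all lie within distance $1$ of $y^*$, and $P_j=e^{\hat x_j}$ by (7). Put
$$Y=\sigma(x-y^\sigma),\qquad\rho=\frac{h}{7C\theta\sigma}.$$
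Then $Y'=Y+w'$, $\rho\|Y\|_\infty\le h$, $\rho\le\theta/20$ and $\rho\theta\le1/\sigma$. Write $\langle a,b\rangle=\sum_jm_ja_jb_j$ and $\|a\|^2=\langle a,a\rangle$.

Let
$$\varphi(F)=\sigma\sum_jp_j^*e^{F_j/\sigma}-\sum_iB_iG_i(F)-\text{const}.$$
This function is convex, and its gradient $e^x-s(x)$ vanishes at $x=y^\sigma$. Choose the constant so that the minimum is $0$. On the cube $\|x-y^*\|_\infty\le1$, the $j$th term of the first sum has second derivative in $[m_j/(1100\sigma),\,hm_j]$, by (7). In particular,
$$\varphi(F)\ge\|Y\|^2/(2200\sigma). \tag{15}$$

Let $g=e^{\hat x}-\hat s$. By (10), (8) and the upper bound on the second derivatives, every $Z$ satisfies
$$\varphi(F')-\varphi(Z)\le g\cdot(F'-Z)+\tfrac13\|\Delta\|^2.$$
Take $Z=F-\rho Y$. Convexity gives $\varphi(Z)\le(1-\rho)\varphi(F)$, so
$$\varphi(F')-\varphi(F)\le-\rho\varphi(F)+g\cdot(w'+\rho Y)+\tfrac13\|\Delta\|^2. \tag{16}$$
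Summing (9) over $j$, with $z=-\rho Y_j$ for good $j$, gives
$$\tfrac12\|w'+\rho Y\|^2-\tfrac12\|w+\rho Y\|^2\le-g\cdot(w'+\rho Y)-\theta\langle w',w'+\rho Y\rangle-\tfrac12\|\Delta\|^2+\xi. \tag{17}$$

Define
$$V=\varphi(F)+\tfrac12\|w+\rho Y\|^2+\tfrac12\rho(\theta-\rho)\|Y\|^2.$$
Replacing $Y$ by $Y'$ in $\frac12\|w'+\rho Y\|^2+\frac12\rho(\theta-\rho)\|Y\|^2$ adds exactly $\rho\theta\langle w',Y\rangle+(\rho+\frac12\rho\theta)\|w'\|^2$. Adding this to (16) and (17),
$$V'-V\le-\rho\varphi(F)-\tfrac\theta2\|w'\|^2-\tfrac16\|\Delta\|^2+\xi\le-\rho\big(\varphi(F)+\|w\|^2\big)+\xi.$$
The last step uses $\|w\|^2\le2\|w'\|^2+2\|\Delta\|^2$. By (15), $V=O(\varphi(F)+\|w\|^2)$. Hence $V'\le(1-\Omega(\rho))V+\xi$.

Initially $V=O(\sigma)$, because $\|Y\|_\infty\le\sigma$ and $\nabla\varphi$ has $\ell_1$ norm at most $e+1$ on the cube. Each of $\sigma$, $1/\rho$, $1/\theta$ and $1/m_j$ is at most $e^{O(L)}$. So for large $C_0$, after $O(L/\rho)=O(L^2\Lambda/\varepsilon)$ rounds, (15) gives $\|Y\|_\infty\le\theta$.

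The goods now post $x$, which after rounding still has $\|Y\|_\infty\le2\theta$. The buyers output $b(x)$. By (2), $\|\log s(x)-x\|_\infty\le6\theta$. Lemma 5 gives $\operatorname{err}(b(x))\le20\theta\le\varepsilon$. ∎

## 5. Lower bounds

**Proof of Theorem 3.** Put $\beta=6\varepsilon\le\frac12$, $g=1+\beta$ and $k=\lfloor L/(2\beta)\rfloor$. Then $L/3\le k\beta\le L/2$.

There are goods $0,\dots,k$ and buyers $1,\dots,k$. Buyer $i$ is adjacent to goods $i-1$ and $i$, and has unnormalized budget $B_i=g^i$. Good $j$ has value $a_j=(B_j+B_{j+1})/2$, where $B_0=0$. In market $\mathcal M$ we set $B_{k+1}=g^{k+1}$ in this formula, and in market $\mathcal M'$ we set $B_{k+1}=0$.

Adjacent values differ by a factor of at most $3$. Each buyer holds at least a fraction $\beta g^{-k}$ of the money. Since $\beta g^{-k}/4\ge\varepsilon e^{-L/2}\ge e^{-L}$, both markets satisfy (1) after normalization. Write $\varrho_j=p_j/a_j$.

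(a) In $\mathcal M'$, even splitting gives $\varrho\equiv1$, so it is an equilibrium.

In $\mathcal M$, let $\{0,\dots,l\}$ be the longest initial segment on which $\varrho_j^*\ge\varrho_0^*$. Buyer $l+1$, if there is one, spends nothing on good $l$. So the segment receives exactly $S=\sum_{i\le l}B_i\le B_{l+1}/\beta$. Its total value is $S+B_{l+1}/2$. Therefore
$$\varrho_0^*\le\frac1{1+\beta/2}<e^{-2\varepsilon}. \tag{18}$$
No output of good $0$ is correct in both markets. The markets differ only at distance $2k-1\ge L/(18\varepsilon)$ or more from good $0$.

(b) Run PR on $\mathcal M$, and let $X_j^t=-\sum_{t'<t}\log\varrho_j^{t'}$. Each buyer splits its budget in proportion to $e^{X_j^t}$. So $X^{t+1}=\mathcal T(X^t)$, where
$$\mathcal T(X)_j=X_j-\log\varrho_j(X)=-\log\Big(\frac1{a_j}\sum_{i\sim j}\frac{B_i}{e^{X_{i-1}}+e^{X_i}}\Big).$$
The map $\mathcal T$ is monotone, and $X^1\ge X^0=0$. Hence $X^t\ge0$ for all $t$.

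Define the barrier
$$H_j^t=\alpha_t(g^j+1/\beta),\qquad\alpha_t=\beta^{-2}g^{-k}(1+\beta^2)^t.$$
We claim that $\mathcal T(H^t)\le H^{t+1}$, that is,
$$-\log\varrho_j(H^t)\le\beta^2\alpha_tg^j+\beta\alpha_t.$$
At $H^t$, buyer $i$ spends the fraction $(1+\tau_i)/2$ on good $i$, where $\tau_i=\tanh(\alpha_t\beta g^{i-1}/2)$. By concavity, $\tau_{i+1}\le g\tau_i$. There are three cases.

* For $j=0$, we have $\varrho_0=2/(1+e^{\alpha_t\beta})\ge e^{-\alpha_t\beta}$.
* For $0<j<k$, we have $1-\varrho_j=(g\tau_{j+1}-\tau_j)/(1+g)\le\beta\tau_j\le\frac12$. So $-\log\varrho_j\le2\beta\tau_j\le\beta^2\alpha_tg^j$.
* For $j=k$, we have $\varrho_k\ge1/(1+g)>1/e$, while $\beta^2\alpha_tg^k\ge1$.

This proves the claim, and monotonicity gives $X^t\le H^t$. Now let $t+1\le L/(12\beta^2)=L/(432\varepsilon^2)$. Using $g^{-k}\le e^{-L/6}$,
$$-\log\varrho_0^t\le X_0^{t+1}\le H_0^{t+1}\le2\beta^{-3}e^{-L/12}\le\varepsilon.$$
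With (18), this gives $p_0^t/p_0^*>e^\varepsilon$. ∎

## 6. Consequences

**Proof of Corollary 4.** Make each edge a buyer with budget $1$, and each non-isolated vertex a good with value $1$. The equilibrium prices are the local densities. We can take $\Lambda=1$ and $L=O(\log n)$. A vertex can compute its own demand from the prices its neighbours broadcast. So Theorem 2(a) gives the upper bound.

The lower bound is a standard girth argument. Let $\ell=\lfloor1/(6\varepsilon)\rfloor$. Take a cubic graph with $\Theta(n/\ell)$ vertices and girth $\Omega(\log(n/\ell))$ [ES]. Replace each edge by a path of $\ell$ edges, and pad to $n$ vertices with isolated ones.

On each path, let the $a$th edge give $(\ell+a-1)/(3\ell-1)$ to its left endpoint and the rest to its right endpoint. Every non-isolated vertex then receives $3\ell/(3\ell-1)>e^{2\varepsilon}$. The loads are equal, so this is an equilibrium, and that number is the local density.

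For $\Omega(\varepsilon^{-1}\log n)$ rounds, a vertex cannot distinguish this graph from a forest on the same vertex set. In a forest every local density is below $1$. ∎

**Universally closest refinements.** Consider a distribution instance of [CX] with smallest vertex weight $w_{\min}$. It is a symmetric market, and $L,\Lambda=O(\log(1/(\varepsilon w_{\min})))$ suffice for Theorem 2.

Chan and Xue prove the following [CX, §5.1]. If a refinement has multiplicative error $\tau<1$, then the pair formed by it and its proportional response is within an additive $2\tau$ of the optimum for all hockey-stick divergences simultaneously.

By Theorem 2(b), a pair that is within $\varepsilon$ for all these divergences can be computed in $\tilde O(1/\varepsilon)$ rounds and $\tilde O(|E|/\varepsilon)$ work. By Theorem 1, their own algorithm already finds one in $\tilde O(1/\varepsilon^2)$ rounds. Here $\tilde O$ hides only powers of $\log(1/(\varepsilon w_{\min}))$.

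**Sinkhorn scaling.** Take a nonnegative matrix with positive row targets $B_i$ and column targets $a_j$, each summing to $1$. Let $\pi$ be its row normalization, and set $v_{ij}=a_j$ on its support. One step of PR is then a column scaling followed by a row scaling. If some nonnegative matrix supported within $E$ has the target marginals, then $p^*=a$.

Theorem 1 shows that every column sum is correct within $e^{\pm\varepsilon}$ after $O(L\Lambda^2/\varepsilon^2)$ Sinkhorn iterations. For doubly stochastic scaling of an $n\times n$ zero-one matrix with a perfect matching, this is $O(\varepsilon^{-2}\log^3n)$. The earlier polylogarithmic bounds that I know control only the average error [AWR], or require density or spectral assumptions [He].
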